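\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\FPdim}{FPdim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
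\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Modular categories attached to nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification}: 17B37, 17B08, 18M15.}

\begin{abstract}
We attach finite ribbon categories to every nilpotent orbit of a simple Lie algebra, using tilting modules at a root of unity of odd order. We identify their cohomology with functions on a Slodowy slice, determine their M\"uger centres, and prove a product formula for their Frobenius--Perron dimensions. As an application, every even orbit gives a modular category, which is semisimple only for the regular orbit.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a simple complex Lie algebra, and let $\cT$ be the category of tilting modules for its quantum group at a root of unity of order $\ell$. The prime thick ideals of $\cT$ are indexed by nilpotent orbits \cite{Os,Be2,Be3}. The two extreme orbits come with familiar finite braided categories: the Verlinde category for the regular orbit, and the modules over the small quantum group for the zero orbit. Coulembier, Etingof and Ostrik \cite{CEO} attached a finite tensor category to each \emph{distinguished} orbit. Their work, completed by Coulembier \cite{Co}, also matches all orbits with the kernels of monoidal functors from $\cT$ to abelian tensor categories. Ostrik and Utiralova \cite{OU} studied the distinguished case and found there a Witt class with no semisimple representative. These categories are defined indirectly. As far as we know, their cohomology, M\"uger centre and dimension have been determined only in examples. Here we construct such finite categories for all orbits and compute these three invariants.

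We assume throughout that $\ell$ is odd, larger than the Coxeter number, prime to the index of connection, and prime to $3$ in type $G_2$. Other orders are not treated.

\subsection{The categories}
Let $G$ be the simply connected group of $\g$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple, let $Z$ be its centralizer in $G$, and put $z=\exp(\pi ih)\in Z$. For each finite subgroup $\Gamma\subset Z$ containing $z$, we construct in \S\ref{sec:cat} a finite ribbon category $\cC(e,\Gamma)$ and a ribbon functor $\Phi:\cT\to\cC(e,\Gamma)$ (Theorem \ref{exist}). This functor kills exactly the tilting modules whose support misses $e$. It sends those with support $\overline{Ge}$ to projective objects. For distinguished $e$ and $\Gamma=Z$ we recover the category of \cite{CEO,OU} (Remark \ref{same}).

\subsection{Cohomology and the M\"uger centre}
Let $\cN$ be the nilpotent cone and $S=e+\g^f$ the Slodowy slice. In \S\ref{sec:coh} we prove that
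\[\Ext^\bullet_{\cC(e,\Gamma)}(\one,\one)\cong\C[S\cap\cN]^\Gamma\]
(Theorem \ref{cohomology}). In \S\ref{sec:mug} we show that the M\"uger centre is $\Rep(\Gamma,z)$, the category of $\Gamma$-modules with parity given by $z$ (Theorem \ref{muger}). Thus each even orbit yields a modular category whose cohomology ring is $\C[S\cap\cN]$ (Corollary \ref{modular}). All distinguished orbits are even.

\subsection{Dimensions}
Let $\g_j$ be the $j$-eigenspace of $\operatorname{ad}h$, and put
\begin{equation}\label{de}
d_e=2^{\dim\g_1}\,\ell^{\dim\g_0}\prod_{j>0}\Bigl(2\sin\frac{\pi j}{2\ell}\Bigr)^{-2\dim\g_j}.
\end{equation}
Theorem \ref{dimension}, proved in \S\ref{sec:dim}, states that $\FPdim\cC(e,\Gamma)=|\Gamma|\,d_e$. It also states that $\FPdim\Phi(T)$ is the value of the character of $T$ at $\exp(\pi ih/\ell)$.

For distinguished $e$, a description of the cohomology by the Slodowy slice and a closed formula for the dimension are, as we recall, conjectured in \cite{OU}. We claim no credit for those predictions, and our proofs do not use that paper.

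\subsection{Method}
Our use of a cohomological functor is in the spirit of the work of Comes and Heidersdorf \cite{CH} on Deligne's category $\underline{\Rep}(O_\delta)$. They realize each thick ideal as the kernel of a functor to an abelian category in which the next ideal becomes the projectives. They control these functors by a cohomological functor attached to a self-commuting odd element, and they obtain numerical information by interpolating from large values of the parameter. Here the analogue of the odd element is $e$, and the cohomological functor is the cohomology of the small quantum group restricted to $S$. We also interpolate, in $\ell$, from large primes (Lemma \ref{positive}). The main outside input is Bezrukavnikov's computation of the cohomology of tilting modules \cite{Be2}. Other borrowed arguments are credited where they occur.

\section{Tilting modules and the Slodowy slice}

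\subsection{Notation}
Let $X\supset Q$ be the weight and root lattices, $\Delta^+$ the positive roots, $W$ the Weyl group and $r$ the rank. The groups $W_{\rm aff}=W\ltimes Q$ and $W_{\rm ext}=W\ltimes X$ act on $X$ by the $\ell$-dilated dot action. We write $x^\lambda$ for the basis elements of $\C[X]$. For $a\in\C[X]$ put
\[\chi(a)=\sum_{w\in W}w\Bigl(a\Big/\prod_{\alpha\in\Delta^+}(1-x^{-\alpha})\Bigr),\qquad \chi(\lambda)=\chi(x^\lambda),\]
and let $a^{[1]}$ be the image of $a$ under $x^\lambda\mapsto x^{\ell\lambda}$. We take $h$ dominant and write $\OO=Ge$.

Let $U$ be Lusztig's quantum group at a primitive $\ell$th root of unity $q$, and let $u\subset U$ be the small quantum group. Fractional powers of $q$ are chosen among the $\ell$th roots of unity. The finite dimensional $U$-modules of type $1$ form a ribbon category $\Rep U$. We put $\cD=D^b(\Rep U)=K^b(\cT)$.

Frobenius pullback $E\mapsto E^{[1]}$ embeds $\Rep G$ in the M\"uger centre of $\Rep U$, and the de-equivariantization is the ribbon category of $u$-modules \cite{AG}. Hence, for $M,N\in\cD$, the space
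\[\Ext_u^\bullet(M,N)=\Ext^\bullet_U(M,N\otimes\C[G]^{[1]})\]
is a $G$-module. Composition and tensor product of such classes are equivariant, and the braiding and twist are natural with respect to them.

By \cite{GK} we have $\Ext^\bullet_u(\one,\one)=\C[\cN]$, with linear functions in degree $2$, and each $\Ext^\bullet_u(M,N)$ is a finitely generated module over this ring. We write $\supp M$ for the support of $\Ext_u^\bullet(M,M)$. It contains $\supp(M\otimes N)$, as well as the supports of $\Ext_u^\bullet(M,N)$ and $\Ext_u^\bullet(N,M)$. The \emph{Kazhdan degree} of a class is its cohomological degree plus its $h$-weight. The ideals of $e$ and of $S$ in $\C[\g]$ are homogeneous for this grading, and $\C[S]$ is a polynomial ring on generators of degree at least $2$.

\subsection{Known results}
Part (1) of the next theorem is from \cite{Be2}, part (2) is from \cite{AH1,AH2}, and part (3) combines \cite{Os,Be2,Be3}. See also the summary in \cite[\S\S3--4]{AHR}.

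\begin{theorem}\label{input}
(1) An indecomposable tilting module has nonzero $u$-cohomology if and only if it is $T(w\cdot0)$ with $w\in W_{\rm ext}$ minimal in $WwW$. These modules are labelled bijectively as $T(\OO,V)$, where $\OO$ is a nilpotent orbit and $V$ is an irreducible representation of the corresponding group $Z$. The module $\Ext^\bullet_u(\one,T(\OO,V))$ is a coherent sheaf on the reduced variety $\overline\OO$, with fibre $V$ at $e$.

(2) This fibre has Kazhdan degree $0$.

(3) The support of an indecomposable tilting module is an orbit closure, and $\supp T(\OO,V)=\overline\OO$. A tilting module $T'$ lies in the thick ideal generated by $T$ if and only if $\supp T'\subset\supp T$.
\end{theorem}

Let $\pi:\tN=G\times^B\mathfrak n\to\cN$ be the Springer resolution, where $B$ is the negative Borel subgroup. Let $G_{\rm ad}$ be the adjoint group.

\begin{theorem}[\cite{ABG}; see also \cite{Be2}]\label{ABG}
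There is a triangulated functor $\Psi:D^b\mathrm{Coh}^{G_{\rm ad}\times\C^\times}(\tN)\to\cD$ with the following properties. It turns the grading shift into the cohomological shift, and it satisfies $\Psi(E\otimes\cF)=E^{[1]}\otimes\Psi\cF$ and $\Psi\cO=\one$. The Euler character of $\Psi\cO(\lambda)$ is $\chi(\ell\lambda)$. It induces isomorphisms
\[\Ext^\bullet_{\tN}(\cF,\cF')\cong\Ext^\bullet_u(\Psi\cF,\Psi\cF')\]
compatible with composition.
\end{theorem}

The groups on the left are non-equivariant. The isomorphism is the equivariant one of \cite{ABG}, applied to $\cF'\otimes\C[G_{\rm ad}]$. We use it to normalize the identification $\Ext^\bullet_u(\one,\one)=\C[\cN]$.

\begin{lemma}\label{supp Psi}
We have $\supp\Psi\cF\subset\pi(\supp\cF)$.
\end{lemma}

\begin{proof}
A homogeneous $b\in\C[\cN]$ gives two elements of $\Ext^\bullet_{\tN}(\cF,\cF)$: multiplication by the function $b$, and the cup product with $b$ on $\Psi\cF$. Both are natural in $\cF$ with respect to all Ext classes. It suffices to show that their difference $n_\cF$ is nilpotent.

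We have $n_\cO=0$. So $n_{\cO(\lambda)}\in H^\bullet(\tN,\cO)=\C[\cN]$ annihilates $H^0(\tN,\cO(\lambda))$. This module is nonzero and torsion free, whence $n_{\cO(\lambda)}=0$. By the long exact sequence for $\Ext^\bullet(\cF,-)$, nilpotence passes from two terms of a triangle to the third term $\cF$. The line bundles and their grading shifts generate the category.
\end{proof}

\subsection{Restriction to the slice}
For $M,N\in\cD$ define
\[[M,N]=\Ext^\bullet_u(M,N)\otimes_{\C[\g]}\C[S].\]
This is a finitely generated $Z$-equivariant $\C[S]$-module. Its pieces $[M,N]^i$ for the Kazhdan grading are finite dimensional and vanish for $i\ll0$. On $[M,N]^0$ the element $z$ acts by the parity of the cohomological degree.

The action map $G\times S\to\g$ is smooth, so restriction of equivariant sheaves to $S$ is exact. Hence triangles in either variable give long exact sequences. If $E_j$ is the $j$-eigenspace of $h$ in $E\in\Rep G$, then
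\begin{equation}\label{twist}
[M,E^{[1]}\otimes N]^i=\bigoplus_jE_j\otimes[M,N]^{i-j}.
\end{equation}

Let $\cT_e$ be the thick ideal of tilting modules $T$ with $S\cap\supp T\subset\{e\}$. For $T\in\cT_e$ put $F(T)=[\one,T]$. Recall that an orbit meets $S$ exactly when its closure contains $e$, and that $\overline\OO\cap S$ is the reduced point $e$. By Theorem \ref{input}, $F(T(\OO,V))$ is $V$ in degree $0$, and $F$ vanishes on the other indecomposable objects of $\cT_e$.

It follows that $[P,T]=F(P^*\otimes T)$ lies in degree $0$ for all $P\in\cT$ and $T\in\cT_e$. For a bounded complex $C$ over $\cT_e$, the filtration by brutal truncations therefore gives
\begin{equation}\label{termwise}
[P,C]^i\cong H^i([P,C^\bullet]).
\end{equation}
This isomorphism is $Z$-equivariant and commutes with precomposition by $[P',P]^0$.

Put $D=T(\OO,\C)$. The next lemma is the usual property of a Duflo involution; compare the appendix of \cite{CEO}.

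\begin{lemma}\label{duflo}
There is a morphism $s:\one\to D$ whose class spans $F(D)$ and for which $s\otimes D$ is a split monomorphism. The map $\Hom_U(P,T)\to[P,T]^Z$ is surjective for all $P\in\cT$ and $T\in\cT_e$.
\end{lemma}

\begin{proof}
The algebra $\Hom_U(\one,D\otimes D^*)=\End_U(D)$ is local. So there is an indecomposable summand $D'$ of $D\otimes D^*$ and a map $s:\one\to D'$ which corresponds to an automorphism of $D$. This automorphism factors through $s\otimes D$, which therefore splits. Its image in $[D,D]\neq0$ is invertible. Hence $s$ is nonzero in $F(D')^Z$, and $D'\cong D$.

For the last claim we may assume by duality that $P=\one$ and that $T$ is indecomposable. Then $F(T)^Z=0$ unless $T\cong D$.
\end{proof}

\section{The categories $\cC(e,\Gamma)$}\label{sec:cat}

We first build the projective objects, and then show that modules over them form a tensor category.

\subsection{The projective objects}
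Let $\Gamma$ be either $Z$ or a finite subgroup of $Z$ containing $z$. Let $\cB_\Gamma$ be the additive Karoubi envelope of the category with objects $V\otimes T$, for $V\in\Rep\Gamma$ and $T\in\cT$, and with morphisms
\[\Hom(V\otimes T,V'\otimes T')=\bigl(\Hom_\C(V,V')\otimes[T,T']^0\bigr)^\Gamma.\]
Since $z$ acts by parity, the spaces $[T,T']^0$ define a ribbon category enriched in $\Rep(\Gamma,z)$. So, with the usual sign rule, $\cB_\Gamma$ is a ribbon category in which $\Rep(\Gamma,z)$ is transparent. Its Hom spaces are finite dimensional and $\End(\one)=\C$. Let $\cA_\Gamma\subset\cB_\Gamma$ be the thick ideal generated by $\cT_e$.

\begin{proposition}\label{action}
(1) Let $T\in\cT_e$ and $E\in\Rep G$. Then $E^{[1]}\otimes T$ is represented by a bounded complex $C$ over $\cT_e$, and $C\cong\bigoplus_i(E_i\otimes T)[-i]$ in $K^b(\cA_Z)$.

(2) The functor $\cT_e\to\cA_Z$ is full and essentially surjective.
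\end{proposition}

\begin{proof}
(1) To obtain $C$, tensor a tilting complex for $E^{[1]}$ with $T$. By \eqref{twist} and \eqref{termwise} we have $H^i([P,C^\bullet])\cong E_i\otimes[P,T]$, naturally in $P$. The functors $\Hom_Z(V,-)$ are exact. Hence the complex of projective $\cA_Z$-modules represented by $C$ has $i$th cohomology represented by $E_i\otimes T$. A bounded complex of projectives with projective cohomology splits.

(2) Fullness is Lemma \ref{duflo}. Idempotents lift along surjections of finite dimensional algebras, so the essential image is closed under summands. By (1) it contains $E_i\otimes T$, which is a summand of $C^i$. Every irreducible $Z$-module is a summand of some $E_i$.
\end{proof}

\begin{lemma}\label{local}
If $V$ is an irreducible $\Gamma$-module, then $V\otimes D$ is indecomposable in $\cA_\Gamma$. If $\Gamma=Z$, it is isomorphic to $T(\OO,V)$.
\end{lemma}

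\begin{proof}
Let $A=[D,D]$. The one dimensional module $F(D)$ gives a $Z$-stable factor $\C$ of $A/\rad A$. The corresponding idempotent lies in $(A/\rad A)^Z$. By Lemma \ref{duflo} this ring is a quotient of the local ring $\End_U(D)$. Hence $A/\rad A=\C$.

It follows that $\End(V\otimes D)$ is $\End_\Gamma(V)=\C$ modulo a nilpotent ideal. If $\Gamma=Z$, Proposition \ref{action}(2) shows that $V\otimes D$ comes from an indecomposable $T\in\cT_e$. Then $F(T)=V$, so $T=T(\OO,V)$.
\end{proof}

From now on $\Gamma$ is finite, and we write $\cA=\cA_\Gamma$ and $\cB=\cB_\Gamma$.

\begin{lemma}\label{finite}
(1) The category $\cA$ has finitely many indecomposable objects $P_1,\dots,P_m$. They are all summands of the image of a single $Y_0\in\cT_e$.

(2) Let $V$ be an irreducible $\Gamma$-module. Then $\Hom(V,P_i)$ is one dimensional if $P_i\cong V\otimes D$, and zero otherwise.

(3) For all $i$ and $j$ there is a $k$ such that $P_j$ is a summand of $P_k\otimes P_i$.
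\end{lemma}

\begin{proof}
(1) The split Grothendieck group of $\cT_e$ is an ideal of $\Z[X]^W$. This ring is a finite module over its noetherian subring $\Z[\ell X]^W$. So the ideal is generated over the subring by the classes of finitely many $T_j\in\cT_e$. By Proposition \ref{action}, the split Grothendieck group of $\cA_Z$ is then spanned by the classes of the objects $V\otimes T_j$. By the Krull--Schmidt theorem, each indecomposable object of $\cA_Z$ is a summand of one of these. The same follows for $\cA$, and $\Gamma$ has finitely many irreducible modules. Each of them occurs in a $Z$-module, so Proposition \ref{action}(2) provides $Y_0$.

(2) The object $P_i$ is a summand of some $V'\otimes T$ with $T\in\cT_e$ indecomposable. If $\Hom(V,P_i)\neq0$, then $F(T)\ne0$. Lemma \ref{local} then gives $P_i\cong V''\otimes D$ with $V''$ irreducible. Finally $\Hom(V,V''\otimes D)=\Hom_\Gamma(V,V'')$.

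(3) By (2), $D$ is a summand of $P_i^*\otimes P_i$. By Theorem \ref{input}(3), $D$ generates the ideal $\cA$. So $P_j$ is a summand of $Y\otimes P_i$ for some $Y\in\cB$. It is then also a summand of $(P_j\otimes P_j^*\otimes Y)\otimes P_i$.
\end{proof}

\subsection{The abelian category}
Let $\cC=\cC(e,\Gamma)$ be the category of contravariant linear functors from $\cA$ to finite dimensional vector spaces. It is a finite abelian category. The functor $\Phi:\cB\to\cC$ given by $Y\mapsto\Hom(-,Y)$ identifies $\cA$ with the projectives. Let $L_i$ be the simple top of $P_i$. By Lemma \ref{finite}(2) and duality, $\Phi V$ is simple for each irreducible $\Gamma$-module $V$. We denote it again by $V$.

The category $\cB$ acts on $\cC$ by the exact functors $(Y\otimes L)(P)=L(Y^*\otimes P)$, and $Y\otimes\Phi Y'=\Phi(Y\otimes Y')$. The next proof adapts a Perron--Frobenius argument from \cite{KMMZ}.

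\begin{proposition}\label{split}
The object $P\otimes L$ is projective for all $P\in\cA$ and $L\in\cC$.
\end{proposition}

\begin{proof}
By Lemma \ref{finite}(3), multiplication by $\sum_k[P_k]$ on the split Grothendieck group of $\cA$ has a strictly positive matrix. Let $R=\sum c_i[P_i]$ be its positive eigenvector. By uniqueness, $R^*=R$, and $[Y]R=d(Y)R$ for a ring homomorphism $d$ with all $d(P_i)>0$. Normalize $R$ so that $\sum c_id(P_i)=1$. Put
\[\epsilon(L)=\sum_{i,k}c_i\dim\Ext^1_\cC(P_i\otimes L,L_k).\]
Then $\epsilon$ is subadditive on short exact sequences, and $\epsilon(Y\otimes L)=d(Y)\epsilon(L)$. The multiplicity $[P_i\otimes L_j:L_k]$ equals the multiplicity of $P_j$ in $P_i^*\otimes P_k$. Therefore
\[\epsilon(L_j)=\sum_ic_i\,\epsilon(P_i\otimes L_j)\le\sum_{i,k}c_i[P_i\otimes L_j:L_k]\,\epsilon(L_k)=c_j\sum_kd(P_k)\epsilon(L_k).\]
Multiplying by $d(P_j)$ and summing over $j$ gives the same number on both sides. So equality holds for each $j$. For the simple object $L_j=\Phi\one$ the left side is zero. Hence $\epsilon(L_k)=0$ for all $k$, and $\epsilon$ vanishes identically.
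\end{proof}

\begin{theorem}\label{exist}
The category $\cC(e,\Gamma)$ is a finite ribbon tensor category, and $\Phi$ is a ribbon functor. For $T\in\cT$ we have $\Phi T=0$ if and only if $e\notin\supp T$.
\end{theorem}

\begin{proof}
We follow the construction of \cite[\S2]{BEO}. Extend the tensor product of $\cA$ to $\cC$ so that it is right exact in each variable. Presenting $\Phi Y$ by projectives and using exactness of the action gives $\Phi Y\otimes L\cong Y\otimes L$. So the simple object $\one=\Phi\one$ is a unit, $\Phi$ is monoidal, and the braiding and twist extend.

The map $D^*\to\one$ is an epimorphism in $\cC$, and hence so is $D^*\otimes L\to L$. Thus the exact functor $D^*\otimes-$ is faithful. By Proposition \ref{split}, the functor $D^*\otimes L\otimes-$ is exact. It follows that $L\otimes-$ is exact. When the tensor product is biexact, the cokernel of a map between dualizable objects is dualizable. So $\cC$ is rigid.

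If $e\notin\supp T$, then $[T,T]=0$. Otherwise $D$ lies in the ideal generated by $T$, and so $\Phi T\neq0$.
\end{proof}

\begin{proposition}\label{kernel}
The morphisms of $\cT$ killed by $\Phi$ form the largest tensor ideal which does not contain $\mathrm{id}_D$.
\end{proposition}

\begin{proof}
Suppose that a tensor ideal contains a morphism $v$ with $\Phi v\ne0$. By duality we may assume that $v$ has source $\one$. Then $\Phi(v\otimes s)\neq0$, and the target of $v\otimes s$ lies in $\cT_e$. Only the summands isomorphic to $D$ have nonzero invariants in $F$. So some component $s':\one\to D$ satisfies $\Phi s'=c\,\Phi s$ with $c\neq0$. Compose $s'\otimes D$ with a retraction of $s\otimes D$. The result is an endomorphism of $D$ which $\Phi$ sends to $c$. It is therefore invertible, and it lies in the ideal.
\end{proof}

\begin{remark}\label{same}
Let $e$ be distinguished, so that $Z$ is finite. By Propositions \ref{action} and \ref{kernel}, the projective objects of $\cC(e,Z)$ form the minimal thick ideal in the quotient of $\cT$ by this largest tensor ideal. So $\cC(e,Z)$ is the category attached to $e$ in \cite{CEO,OU}.
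\end{remark}

\section{Cohomology}\label{sec:coh}

The functor $\Phi$ extends termwise to a monoidal functor $\cD\to D^b(\cC)$. We show that on Ext groups it is restriction to the slice.

\subsection{Minimal complexes}
Every object of $\cD$ is represented by a \emph{minimal} tilting complex, meaning that the differentials lie in the radical of $\cT$. Such complexes were related to tensor ideals by Gruber \cite{Gr}.

\begin{lemma}\label{minimal}
If $C$ is a minimal tilting complex, then $\supp C^i\subset\supp C$ for all $i$.
\end{lemma}

\begin{proof}
For this proof, choose $e$ in any maximal orbit of $\bigcup_i\supp C^i$. It suffices to show that $e\in\supp C$. All terms of $C$ lie in $\cT_e$, and some term is nonzero in $\cA_Z$. By fullness, $C$ remains minimal in $\cA_Z$, so it is not contractible there. If $e\notin\supp C$, then \eqref{termwise} shows that $C$ represents a bounded acyclic complex of projective $\cA_Z$-modules. Such a complex is contractible, a contradiction.
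\end{proof}

\subsection{The cohomology ring}

\begin{theorem}\label{cohomology}
For $M\in\cD$ and $V\in\Rep\Gamma$ there are natural isomorphisms
\begin{equation}\label{ext}
\Hom_\Gamma(V,[\one,M]^i)\cong\Ext^i_\cC(V,\Phi M).
\end{equation}
They induce an isomorphism of graded algebras $\C[S\cap\cN]^\Gamma\cong\Ext^\bullet_\cC(\one,\one)$.
\end{theorem}

\begin{proof}
If $M\in K^b(\cT_e)$, then $\Phi M$ is a bounded complex of injectives, and \eqref{ext} follows from \eqref{termwise}. In particular:
\begin{equation}\label{conn}
\text{if $M\in K^b(\cT_e)$ and $\Phi M\in D^{\ge n}(\cC)$, then $[\one,M]^i=0$ for $i<n$.}
\end{equation}

Let $J$ be the complex $s:\one\to D$ in degrees $0$ and $1$. The projection $J\to\one$ has cone $D$. Its powers fit into triangles $J^{\otimes n}\to\one\to B_n$, where $B_n$ is a complex over $\cT_e$ in nonnegative degrees. The map $\Phi s$ is a monomorphism, so $\Phi(J^{\otimes n})$ has cohomology only in degree $n$. Hence, for fixed $M$ and $i$ and for large $n$,
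\[\Ext_\cC^i(V,\Phi M)\cong\Ext^i_\cC(V,\Phi(M\otimes B_n))\cong\Hom_\Gamma(V,[\one,M\otimes B_n]^i).\]
The map $M\to M\otimes B_n$ thus defines a natural map \eqref{ext}. To see that it is bijective, we prove the vanishing of
\[K^i(M)=\varprojlim_n\,[\one,M\otimes J^{\otimes n}]^i.\]

Applying \eqref{conn} to $M\otimes J^{\otimes n}\otimes D$ shows that this system is eventually constant in each degree. So $K$ is a cohomological functor with values in graded $\C[S]$-modules, and $K(E^{[1]}\otimes M)=E\otimes K(M)$. By \eqref{conn}, $K$ vanishes on $K^b(\cT_e)$. The exact sequence
\[[\one,M\otimes B_n]^{i-1}\to[\one,M\otimes J^{\otimes n}]^i\to[\one,M]^i\]
shows that $K(M)$ is bounded below, because the first term vanishes for $i\ll0$ uniformly in $n$.

Choose a finite graded equivariant free resolution $\mathcal Q_\bullet$ of $\C[\overline\OO]$ over $\C[\g]$. Pull it back to $\tN$ and apply $\Psi$, obtaining $C\in\cD$. By Lemmas \ref{supp Psi} and \ref{minimal} we have $C\in K^b(\cT_e)$. Hence $K(C\otimes M)=0$.

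On the other hand, the brutal filtration of $\mathcal Q_\bullet$ filters $C$ by sums of shifted Frobenius twists. This gives a spectral sequence with finitely many columns, converging to $K(C\otimes M)$, with first page $\mathcal Q_\bullet\otimes_{\C[\g]}K(M)$. The restriction of $\mathcal Q_\bullet$ to $S$ resolves $\C[\overline\OO\cap S]=\C$. So the second page consists of the groups
\[\Tor_j^{\C[S]}(\C,K(M)).\]
An element of $\Tor_j$ of Kazhdan degree $i$ has total degree $i-j$. The differentials lower $j$ and raise the total degree by one.

Suppose that $K(M)\neq0$, and let $i_0$ be its lowest degree. The generators of $\C[S]$ have degree at least $2$. By the Koszul resolution, $\Tor_j$ lies in total degrees at least $i_0+j$. So the nonzero part of $\Tor_0$ in degree $i_0$ survives, a contradiction. This proves \eqref{ext}.

It remains to compare products, where $V=\one$. Let $C,C'\in K^b(\cT_e)$. Classes of degrees $i$ and $j$ lift to the brutal truncations $C^{\ge i}$ and $C'^{\ge j}$. So under \eqref{termwise} their cup product is given by $F(C^i)\otimes F(C'^j)\to F(C^i\otimes C'^j)$. On $\Gamma$-invariants, which are even, this is the tensor product of morphisms in $\cC$. Now take $C=C'=B_n$. For large $n$, the map $\one\to B_n\otimes B_n$ induces an isomorphism on $\Ext_\cC^{i+j}(\one,\Phi(-))$. Multiplicativity follows by naturality.
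\end{proof}

\section{The M\"uger centre}\label{sec:mug}

We use translation functors as in \cite[II.7, II.E.11, II.H]{Ja}.

\begin{theorem}\label{muger}
The M\"uger centre of $\cC(e,\Gamma)$ is $\Rep(\Gamma,z)$.
\end{theorem}

\begin{proof}
For $Y\in\cT$, the partial trace of the double braiding with $\Phi Y$ is an endomorphism $c_Y$ of the identity functor of $\cC$. Its only eigenvalue on $V\otimes\Phi T(\lambda)$ is the value of the character of $Y$ at $q^{2(\lambda+\rho)}$. Our assumptions on $\ell$ make the pairing $q^{2(\lambda,\mu)}$ perfect on $X/\ell X$. So these eigenvalues separate the $W_{\rm ext}$-orbits $[\lambda]$ in $X$. We obtain a decomposition $\cC=\bigoplus\cC_{[\lambda]}$, compatible with the linkage decomposition of $\cT$.

Let $L$ be a simple transparent object. Then $c_Y$ acts on $N\otimes L$ as $c_Y\otimes\mathrm{id}_L$. So tensoring with $L$ preserves each $\cC_{[\lambda]}$, and in particular $L\in\cC_{[0]}$. Embed $L$ in $V\otimes\Phi T$ with $T\in\cT_e$ indecomposable. Then $T=T(w\cdot0)$ for some $w\in W_{\rm ext}$ which is minimal in $Ww$.

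Suppose that $w\sigma<w$ for a simple reflection $\sigma\in W$. Let $\varpi$ be the corresponding fundamental weight. The weight $\mu=-\varpi$ lies on the $\sigma$-wall of the fundamental alcove and on no other wall. The module $T$ is the translation of $T(w\cdot\mu)$ out of the wall, so it is a summand of $T(\varpi)\otimes T(w\cdot\mu)$. Hence
\[\Hom_\cC\bigl(\Phi T(\varpi)^*\otimes L,\ V\otimes\Phi T(w\cdot\mu)\bigr)\neq0.\]
It follows that $T(\varpi)^*$ has a nonzero component in the class $[\mu]$. Its weights lie in $\mu+Q$, and $[\mu]\cap(\mu+Q)=W_{\rm aff}\cdot\mu$ because $\ell X\cap Q=\ell Q$. So this component is the translation of $\one$ to the wall. That module has character $\chi(\mu)=0$, a contradiction.

Thus $w$ is minimal in $WwW$. Since $T\in\cT_e$ and $\Phi T\neq0$, Theorem \ref{input} gives $T=T(\OO,V')$. By Lemma \ref{local}, $V\otimes\Phi T$ is a sum of indecomposable injectives $V''\otimes\Phi D$, which have socles $V''$. Hence $L\in\Rep\Gamma$.

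Subquotients of transparent objects are transparent. So it remains to exclude extensions between objects of $\Rep\Gamma$. The ring $\C[S\cap\cN]$ vanishes in degree $1$. Hence $\Ext^1_\cC(V,\one)=0$ for all $V\in\Rep\Gamma$ by Theorem \ref{cohomology}, which suffices by duality.
\end{proof}

A finite ribbon category is \emph{modular} if its M\"uger centre is trivial.

\begin{corollary}\label{modular}
Let $e$ be even. There is a modular category $\cC(e)$ such that $\cC(e,\langle z\rangle)$ is $\cC(e)$ if $z=1$, and is $\cC(e)\boxtimes\mathrm{sVec}$ otherwise. Its cohomology ring is $\C[S\cap\cN]$. In particular, it is not semisimple unless $e$ is regular.
\end{corollary}

\begin{proof}
As $e$ is even, $z$ is central in $G$ and acts trivially on $S$. If $z=1$, apply Theorems \ref{cohomology} and \ref{muger}. Otherwise, give $V\otimes T(\lambda)$ the degree $\lambda(h)$ plus the parity of $V$, taken modulo $2$. Since $\ell$ is odd, $z$-invariant morphisms preserve this degree. So $\cC(e,\langle z\rangle)$ is $\Z/2$-graded, and the transparent odd line has degree $1$. Let $\cC(e)$ be the part of degree $0$. Then $\cC(e,\langle z\rangle)\simeq\cC(e)\boxtimes\mathrm{sVec}$, and the same two theorems give the claims.
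\end{proof}

\section{Frobenius--Perron dimensions}\label{sec:dim}

Put $t=\exp(\pi ih/\ell)$, so that $t^\ell=z$. We write $Y(t)$ for the value at $t$ of the character of $Y$. For $T\in\cT_e$ put $\rk T=\dim F(T)$, and extend $\rk$ linearly to the span of the characters of such modules. We first compute $\rk$ on one virtual character. We then prove a positivity property of $t$, and combine the two.

\subsection{A virtual character}
The next proof uses the partial resolution behind McGovern's formula for functions on $\OO$ \cite{McG}.

\begin{proposition}\label{omega}
There is a complex linear combination $\omega$ of characters of tilting modules supported in $\overline\OO$ such that $\omega(t)\neq0$ and
\[\rk(Y\omega)=Y(t)\,\omega(t)/d_e\qquad\text{for all }Y\in\Z[X]^W.\]
\end{proposition}

\begin{proof}
Let $\Delta_j=\{\alpha\in\Delta^+\mid\alpha(h)=j\}$ and $n=|\Delta_0|$. Let $G_0$ be the centralizer of $h$ and $W_0$ its Weyl group. Write $\chi_0$ for the analogue of $\chi$ for $G_0$. Put
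\[\kappa=\prod_{\alpha\in\Delta_0\cup\Delta_1}(1-x^\alpha),\qquad\delta=\prod_{\alpha\in\Delta^+}(1-x^\alpha),\qquad\omega_a=\chi(\kappa^{[1]}a)\quad(a\in\C[X]).\]
Let $I$ be the complex span of the characters of the tilting modules supported in $\overline\OO$.

\emph{Step 1: $\omega_a\in I$.} Let $\cG$ be the structure sheaf of $G\times^B\g_{\le-2}\subset\tN$. This subvariety maps onto $\overline\OO$. By the Koszul resolution, $\Psi\cG$ has Euler character $\omega_1$. So $\omega_1\in I$ by Lemmas \ref{supp Psi} and \ref{minimal}.

The space $I$ is stable under translation functors. For $y\in W_{\rm aff}$, crossing the $\sigma$-wall sends $\chi(y\cdot0)$ to $\chi(y\cdot0)+\chi(y\sigma\cdot0)$. Translation to a weight $\mu$ of the closed fundamental alcove sends $\chi(y\cdot0)$ to $\chi(y\cdot\mu)$. Combining these, the operator $\chi(y\cdot0)\mapsto\chi(y\cdot\mu)$ maps the principal block part of $I$ into $I$ for every $\mu\in X$. It sends $\omega_1$ to $\omega_{x^\mu}$.

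\emph{Step 2: a formula for $\rk\omega_a$.} Define $\phi:\C[X]\to\C[X]$ by $\phi(x^{\ell\lambda})=x^\lambda$ and $\phi(x^\lambda)=0$ for $\lambda\notin\ell X$. We claim that
\begin{equation}\label{rank}
\rk\omega_a=\chi_0(\phi(a\delta))(z).
\end{equation}
For a tilting module $T$ supported in $\overline\OO$, let $\eta(T)\in K^G(\overline\OO)$ be the class of its even $u$-cohomology minus the class of its odd $u$-cohomology. Since $z$ acts on $F(T)$ by parity, $\rk T$ is the trace of $z$ on the fibre of $\eta(T)$ at $e$.

The multiplicity in $\eta(T)$ of a simple $G$-module $E$ is the Euler characteristic of $\Ext^\bullet_U(E^{[1]},T)$. This is the standard inner product of the two characters. Write $\mathrm{CT}$ for the constant term and $\bar E$ for the character of $E^*$. By Weyl's integration formula, the multiplicity of $E$ in $\eta(\omega_a)$ is
\[\mathrm{CT}(\kappa^{[1]}a\,\delta\,\bar E^{[1]})=\mathrm{CT}(\kappa\,\phi(a\delta)\,\bar E).\]
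The multiplicity of $E$ in $R\pi_*\cO(\lambda)$ is $\mathrm{CT}(x^\lambda\bar E)$, so its multiplicity in $R\pi_*\cG(\lambda)$ is $\mathrm{CT}(\kappa x^\lambda\bar E)$.

Classes in $K^G(\overline\OO)$ are determined by their multiplicities. Indeed, by \cite{Be1} this group embeds in $K^G(\cN)$, which has the basis $R\pi_*\cO(\lambda)$ with $\lambda$ dominant. So if $\phi(a\delta)=\sum b_\lambda x^\lambda$, then $\eta(\omega_a)=\sum b_\lambda[R\pi_*\cG(\lambda)]$.

Over $\OO$, the map $G\times^B\g_{\le-2}\to\overline\OO$ is a fibre bundle whose fibre at $f$ is the flag variety of $G_0$. So the fibre of $R\pi_*\cG(\lambda)$ at $f$ has $Z$-character $\chi_0(\lambda)$. The fibres at $e$ and $f$ are isomorphic as $Z$-modules, via the Weyl element of the triple. This proves \eqref{rank}.

\emph{Step 3: the choice of $a$.} Choose $a$ so that $a-1$ vanishes to high order at $t$, and $a$ vanishes to high order at every other point of the maximal torus of order dividing $2\ell$. Put $\omega=\omega_a$ and $\gamma=\prod_{\alpha(h)>0}(1-\alpha(t))$.

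For all roots we have $|\alpha(h)|<2\ell$, since $\ell$ exceeds the Coxeter number. As $G$ is simply connected, the stabilizer of $t$ in $W$ is therefore $W_0$. Only the terms of $\chi(\kappa^{[1]}a)$ indexed by $W_0$ contribute at $t$, and they give
\[\omega(t)=|W_0|\,(-\ell)^n\,2^{|\Delta_1|}\,/\,\bar\gamma\ \neq0.\]

Next, $Y\omega=\omega_{aY}$. For $\xi$ in the Cartan subalgebra,
\[\phi(aY\delta)(z\exp\xi)=\ell^{-r}\sum_{\tau^\ell=z}(aY\delta)(\tau\exp(\xi/\ell)).\]
We divide by $\prod_{\alpha\in\Delta_0}(1-\exp(-\alpha(\xi)))$, sum over $W_0$, and let $\xi\to0$ along a generic line. Only $\tau=t$ contributes, and \eqref{rank} gives
\[\rk(Y\omega)=|W_0|\,\ell^{-r}(-\ell)^{-n}\,\gamma\,Y(t).\]
The proposition follows, because $d_e=2^{|\Delta_1|}\ell^{r+2n}/|\gamma|^2$.
\end{proof}

\subsection{Interpolation from large primes}

\begin{lemma}\label{positive}
We have $T(t)\ge0$ for every $T\in\cT$.
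\end{lemma}

\begin{proof}
Fix $w\in W_{\rm aff}$ minimal in $Ww$. Let $n_{y,w}$ be the values at $1$ of the antispherical Kazhdan--Lusztig polynomials. Let $m$ be an integer larger than the Coxeter number, and let $\lambda$ be a weight in the closed fundamental alcove for the $m$-dilated dot action. Put
\[\theta_{m,\lambda}=\sum_yn_{y,w}\,\chi(y\cdot_m\lambda).\]
By Soergel's formula \cite{So} (see also \cite{ABG,Be2}), $\theta_{\ell,0}$ is the character of $T(w\cdot0)$. By translation, the character of each indecomposable object of $\cT$ is a positive multiple of $\theta_{\ell,\lambda}$ for suitable $w$ and $\lambda$.

Let $N=|\Delta^+\setminus\Delta_0|$. Let $W_{\rm aff}$ act on $X\otimes\mathbb R$ without shift or dilation, and define
\[\Theta(\xi)=i^{-N}\sum_yn_{y,w}\sum_{v\in W}\operatorname{sgn}(v)\,\exp\bigl(\pi i\langle vy\xi,h\rangle\bigr)\prod_{\alpha\in\Delta_0}\langle vy\xi,\alpha^\vee\rangle.\]
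This continuous function does not depend on $m$. Apply $\prod_{\alpha\in\Delta_0}\partial_{\alpha^\vee}$ to the numerator and the denominator of Weyl's character formula at $\pi ih/m$. Since $\sin(\pi\alpha(h)/2m)>0$ whenever $\alpha(h)>0$, we obtain
\[\theta_{m,\lambda}(\exp(\pi ih/m))=C_m\,\Theta\Bigl(\frac{\lambda+\rho}{m}\Bigr)\qquad\text{with }C_m>0.\]
So it suffices to prove that $\Theta\geq0$ on the closed fundamental alcove.

Let $m=p$ be a prime, and let $G_p$ be the split form of $G$ over $\overline{\mathbb F}_p$. By \cite{AMRW}, the character of the tilting $G_p$-module of highest weight $w\cdot_p0$ is given by the antispherical $p$-Kazhdan--Lusztig polynomials. For our fixed $w$ and large $p$ these are the ordinary polynomials. By translation, every $\theta_{p,\lambda}$ is then the character of a tilting $G_p$-module.

For large $p$ the triple also gives a homomorphism $SL_2\to G_p$ with cocharacter $h$. The fundamental tilting modules restrict to $SL_2$-modules with all weights less than $p$, and such modules are tilting. Every indecomposable tilting $G_p$-module is a summand of a tensor product of fundamental ones. So its restriction is tilting as well.

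At $\exp(\pi i/p)$, the character of the tilting $SL_2$-module $T(k)$ has the value $\sin((k+1)\pi/p)/\sin(\pi/p)$ if $k\le p-2$, and the value $0$ otherwise. Hence $\Theta((\lambda+\rho)/p)\ge0$. As $p$ and $\lambda$ vary, these points are dense in the alcove.
\end{proof}

\subsection{The dimension formula}

\begin{theorem}\label{dimension}
For every $Y\in\cT$ we have $\FPdim\Phi Y=Y(t)$. Moreover,
\[\FPdim\cC(e,\Gamma)=|\Gamma|\,d_e.\]
In particular, $\FPdim\cC(e)=d_e$ for even $e$.
\end{theorem}

\begin{proof}
Write $\psi=\FPdim\circ\,\Phi$. For $T\in\cT_e$ we have $\rk T=\dim\Hom_\cC(\C[\Gamma],\Phi T)$. Since $\Phi\omega$ is a virtual projective object, the formula
\[\Lambda(L)=d_e\,\omega(t)^{-1}\dim\Hom_\cC(\C[\Gamma],L\otimes\Phi\omega)\]
defines a linear functional on the Grothendieck group of $\cC$. By Proposition \ref{omega}, $\Lambda(\Phi Y)=Y(t)$. As $\cC$ has finitely many simple objects, there is a constant $c$ with $Y(t)\le c\,\psi(Y)$ for all $Y\in\cT$. Passing to tensor powers gives $Y(t)\le\psi(Y)$.

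Next we note that $D(t)>0$. Otherwise Lemma \ref{positive} would force all characters in the ideal generated by $D$ to vanish at $t$, contrary to $\omega(t)\neq0$. We also have $\Lambda(V\otimes L)=\dim V\cdot\Lambda(L)$ for $V\in\Rep\Gamma$. So Lemma \ref{local} gives $T(\OO,V)(t)=\dim V\cdot D(t)$. The other indecomposable objects of $\cT_e$ have rank $0$ and are nonnegative at $t$. Hence
\begin{equation}\label{lower}
T(t)\ge D(t)\rk T\qquad(T\in\cT_e).
\end{equation}

Let $Y\in\cT$ contain the module $Y_0$ of Lemma \ref{finite} as a summand. Multiplication by $\Phi Y$ on the split Grothendieck group of $\cA$ has a strictly positive matrix. Its Perron--Frobenius eigenvector is the regular element $R_\cC=\sum_i\FPdim(L_i)[P_i]$, whose dimension is $\FPdim\cC$ \cite[\S6.1]{EGNO}. This element is self-dual, so $\dim\Hom(\C[\Gamma],R_\cC)=|\Gamma|$. Thus, for every linear combination $P$ of characters of objects of $\cT_e$,
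\begin{equation}\label{limit}
\lim_{k\to\infty}\frac{\rk(Y^kP)}{\psi(Y)^k}=\frac{|\Gamma|\,\psi(P)}{\FPdim\cC}.
\end{equation}

By \eqref{lower} we have $Y(t)^k\ge\rk(Y^kD)$. So \eqref{limit} with $P=D$ gives $Y(t)\ge\psi(Y)$. Therefore $Y(t)=\psi(Y)$ whenever $Y$ contains $Y_0$, and by additivity for all $Y$.

Finally take $P=\omega$ in \eqref{limit}. By Proposition \ref{omega} the left side is $\omega(t)/d_e$. The right side is $|\Gamma|\,\omega(t)/\FPdim\cC$, and $\omega(t)\neq0$.
\end{proof}

\begin{example}
For $e=0$ the category $\cC(e)$ is $\Rep u$, and $d_e=\ell^{\dim\g}$. For regular $e$ we recover the dimension of the modular part of the Verlinde category,
\[d_e=\ell^r\prod_{\alpha\in\Delta^+}\bigl(2\sin(\pi\operatorname{ht}(\alpha)/\ell)\bigr)^{-2}.\]
\end{example}

\begin{example}
The subregular orbit of $G_2$ has $Z=S_3$, and $\dim\g_j=4,4,1$ for $j=0,2,4$. Hence
\[d_e=\ell^4\,\bigl(2\sin(\pi/\ell)\bigr)^{-8}\bigl(2\sin(2\pi/\ell)\bigr)^{-2},\]
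which is about $3054.07$ for $\ell=7$. The subregular orbits in types $D$ and $E$ are also even. So every Kleinian singularity of type $D$ or $E$ is the spectrum of the cohomology ring of a modular category.
\end{example}

\section{Further questions}

\subsection{Other roots of unity}
We have not treated even $\ell$, nor $\ell$ divisible by $3$ in type $G_2$. The main missing ingredients are the analogues of Theorems \ref{input} and \ref{ABG} in those cases. One should also expect changes in the M\"uger centre and in the constant factor of \eqref{de} when $\ell$ is not prime to the index of connection.

\subsection{Witt classes}
Let $e$ be distinguished but not regular. In view of \cite{OU}, one may ask whether $\cC(e)$ is ever Witt equivalent to a semisimple category. One may also ask whether these classes are independent modulo the semisimple ones as $\ell$ varies.

\subsection{Simple objects}
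Lemma \ref{finite} shows that $\cC(e,\Gamma)$ has finitely many simple objects, but it does not count them. We expect a formula in terms of the Springer representation on the cohomology of $\pi^{-1}(e)$.

\begin{thebibliography}{AMRW}

\bibitem[ABG]{ABG} S.~Arkhipov, R.~Bezrukavnikov and V.~Ginzburg. Quantum groups, the loop Grassmannian, and the Springer resolution. {\em J. Amer. Math. Soc.} 17, 2004.

\bibitem[AG]{AG} S.~Arkhipov and D.~Gaitsgory. Another realization of the category of modules over the small quantum group. {\em Adv. Math.} 173, 2003.

\bibitem[AH1]{AH1} P.~Achar and W.~Hardesty. Calculations with graded perverse-coherent sheaves. {\em Q. J. Math.} 70, 2019.

\bibitem[AH2]{AH2} P.~Achar and W.~Hardesty. Silting complexes of coherent sheaves and the Humphreys conjecture. arXiv:2106.04268.

\bibitem[AHR]{AHR} P.~Achar, W.~Hardesty and S.~Riche. Conjectures on tilting modules and antispherical $p$-cells. arXiv:1812.09960.

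\bibitem[AMRW]{AMRW} P.~Achar, S.~Makisumi, S.~Riche and G.~Williamson. Koszul duality for Kac--Moody groups and characters of tilting modules. {\em J. Amer. Math. Soc.} 32, 2019.

\bibitem[Be1]{Be1} R.~Bezrukavnikov. Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone. {\em Represent. Theory} 7, 2003.

\bibitem[Be2]{Be2} R.~Bezrukavnikov. Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves. {\em Invent. Math.} 166, 2006.

\bibitem[Be3]{Be3} R.~Bezrukavnikov. Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group. {\em Israel J. Math.} 170, 2009.

\bibitem[BEO]{BEO} D.~Benson, P.~Etingof and V.~Ostrik. New incompressible symmetric tensor categories in positive characteristic. {\em Duke Math. J.} 172, 2023.

\bibitem[CEO]{CEO} K.~Coulembier, P.~Etingof and V.~Ostrik. Tensor ideals of abelian type and quantum groups. arXiv:2511.08859.

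\bibitem[CH]{CH} J.~Comes and T.~Heidersdorf. Thick ideals in Deligne's category $\underline{\Rep}(O_\delta)$. arXiv:1507.06728.

\bibitem[Co]{Co} K.~Coulembier. On naturality of cohomological support for small quantum groups. arXiv:2611.10519.

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik. {\em Tensor categories}. Amer. Math. Soc., 2015.

\bibitem[GK]{GK} V.~Ginzburg and S.~Kumar. Cohomology of quantum groups at roots of unity. {\em Duke Math. J.} 69, 1993.

\bibitem[Gr]{Gr} J.~Gruber. On minimal tilting complexes in highest weight categories. {\em Algebr. Represent. Theory} 26, 2023.

\bibitem[Ja]{Ja} J.~C. Jantzen. {\em Representations of algebraic groups}, second edition. Amer. Math. Soc., 2003.

\bibitem[KMMZ]{KMMZ} T.~Kildetoft, M.~Mackaay, V.~Mazorchuk and J.~Zimmermann. Simple transitive 2-representations of small quotients of Soergel bimodules. {\em Trans. Amer. Math. Soc.} 371, 2019.

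\bibitem[McG]{McG} W.~McGovern. Rings of regular functions on nilpotent orbits and their covers. {\em Invent. Math.} 97, 1989.

\bibitem[Os]{Os} V.~Ostrik. Tensor ideals in the category of tilting modules. {\em Transform. Groups} 2, 1997.

\bibitem[OU]{OU} V.~Ostrik and A.~Utiralova. A non-semisimple Witt class. arXiv:2602.10519.

\bibitem[So]{So} W.~Soergel. Kazhdan--Lusztig polynomials and a combinatoric for tilting modules, {\em Represent. Theory} 1, 1997; and Character formulas for tilting modules over Kac--Moody algebras, {\em Represent. Theory} 2, 1998.

\end{thebibliography}

\end{document}
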